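\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
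\newcommand{\scrJ}{\mathscr{J}}
\newcommand{\scrK}{\mathscr{K}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\RS}{\sigma_{\mathrm{RS}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Kil}{Kil}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\let\Re\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im\undefined
\DeclareMathOperator{\Im}{Im}

\title[Spectral gap and local mixing]{Essential spectral gap and local mixing for Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a torsion-free, non-elementary Anosov subgroup of a semisimple real algebraic group $G$. We determine when its resonance spectrum, introduced by Guedes Bonthonneau, Lefeuvre and Weich, has an essential spectral gap. This happens exactly when no nonzero linear form turns the Jordan projection into a homomorphism $\Gamma\to\R$, and in particular whenever $\Gamma$ is Zariski dense. Under the same hypothesis, correlations of H\"older functions for the diagonal flow have an asymptotic expansion to all orders, with no Diophantine condition. For Zariski dense Borel Anosov subgroups of groups without compact factors, the expansion holds on $\Gamma\backslash G$. We also show that in higher rank the gap always closes at infinity along the critical hypersurface, and that non-arithmeticity alone does not imply the expansion. The positive results follow from a Dolgopyat estimate valid in every frequency direction.
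\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

On a convex cocompact hyperbolic manifold, exponential mixing of the geodesic flow reflects a strip free of resonances to the left of the leading one. Guedes Bonthonneau, Lefeuvre and Weich \cite{GLW} constructed the higher-rank counterpart of these resonances for Anosov subgroups. Their spectrum is a complex hypersurface, the leading resonance becomes the critical hypersurface $\bC$, and correlations decay like a power of time. In \cite[Theorem 1.8]{GLW}, they expand the correlations of smooth functions to all orders, for Zariski dense subgroups whose Jordan spectrum satisfies a Diophantine condition. They leave five questions open around that theorem.
\begin{enumerate}[label=(Q\arabic*)]
\item Does a Zariski dense subgroup have an essential spectral gap at every point of $\bC$ \cite[\S1.6.3]{GLW}?
\item Is this gap uniform along $\bC$ \cite[\S1.6.3]{GLW}?
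\item Can the Diophantine condition be removed \cite[\S1.4]{GLW}?
\item For Borel Anosov subgroups, does the expansion hold on $\Gamma\backslash G$ \cite[\S1.4]{GLW}?
\item Without Zariski density, are full rank and non-arithmeticity enough for the expansion \cite[\S5.1]{GLW}?
\end{enumerate}
We answer (Q1) and (Q3) positively, under a hypothesis weaker than Zariski density which is also necessary for the gap. We answer (Q4) positively when $G$ has no compact factor. The answer to (Q2) and (Q5) is negative.

\subsection{Setting}\label{ss:setting}

Let $G$ be the group of real points of a connected semisimple real algebraic group. Let $P=MAN^+$ be the Langlands decomposition of a proper parabolic subgroup. We set $L:=MA$, $P^+:=P$, and denote by $P^-=LN^-$ the opposite parabolic. The Lie algebra $\fa$ of $A$ has dimension $k+1$, and $\lambda:G\to\fa$ is the Jordan projection followed by the orthogonal projection onto $\fa$.

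Throughout, $\Gamma<G$ is a torsion-free, non-elementary $P$-Anosov subgroup. It acts properly on an $A$-invariant open set $\Omega\subset G/M$, see \cite{DMS2} and \cite[Theorem 7.13]{GLW}. The manifold $\M:=\Gamma\backslash\Omega$ contains the \emph{trapped set} $\scrJ$, made of the points $\Gamma gM$ such that $gP^+$ and $gP^-$ are limit flags. The right action of $A$ is hyperbolic on $\scrJ$, with stable bundle $E_s$ of rank $d_s=\dim N^+$.

The \emph{critical hypersurface} $\bC\subset\fa^*$ consists of the forms that are positive on the limit cone and have critical exponent $1$. It bounds a convex open set $\bC^+$. For $\varphi\in\bC$, let $u_\varphi\in\fa$ be the vector annihilated by $T_\varphi\bC$ with $\varphi(u_\varphi)=1$. It generates a hyperbolic flow on the compact space $\scrJ/\exp(\ker\varphi)$. The Bowen--Margulis--Sullivan measure $\mu_\varphi$ on $\scrJ$ is the lift, by Lebesgue measure on $\ker\varphi$, of the measure of maximal entropy of this flow.

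The following condition will replace both Zariski density and the Diophantine condition.

\begin{definition}[Non-additive subgroups]
A form $\xi\in\fa^*$ is \emph{additive} if $\gamma\mapsto\xi(\lambda(\gamma))$ is a homomorphism $\Gamma\to\R$. We call $\Gamma$ \emph{non-additive} if the only additive form is $0$.
\end{definition}

Every Zariski dense $\Gamma$ is non-additive. Indeed, $[\Gamma,\Gamma]$ is then Zariski dense, so its Jordan projections span $\fa$ by \cite{Ben97}. If $k=0$, every $\Gamma$ is non-additive, because $\lambda(\gamma)$ and $\lambda(\gamma^{-1})$ lie on the same open half-line for $\gamma\neq e$.

\subsection{Essential spectral gap}

Let $\E_m\to\M$ be the bundle of $m$-forms annihilating the directions of the action, and let $\E_m^\fo$ be its twist by the orientation bundle of $E_s$. We write $\RS\subset\fa^*_\C$ for the union of the resonance spectra of all these bundles, in the sense of \cite[Definition 3.1]{GLW}. It is the zero set of an entire function, recalled in \S\ref{ss:det}. For $\varphi\in\bC$ and $R>0$, set
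\[
d_R(\varphi):=\inf\{|\Re s-\varphi|~:~s\in\RS,\ |\Im s|\geq R\}.
\]

\begin{theorem}[Essential spectral gap]\label{t:gap}
The following are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\Gamma$ is non-additive;
\item $d_R(\varphi)>0$ for every $\varphi\in\bC$ and every $R>0$;
\item $d_R(\varphi)>0$ for some $\varphi\in\bC$ and some $R>0$.
\end{enumerate}
\end{theorem}

The function $d_R$ is $1$-Lipschitz where it is finite, so the gap is uniform on compact subsets of $\bC$. In higher rank it is never uniform on the whole of $\bC$, which is then unbounded.

\begin{theorem}[The gap closes at infinity]\label{t:nonuniform}
Suppose that $k\geq1$. There is $C>0$ such that, for all $R>0$ and all $\varphi\in\bC$ with $|\varphi|\geq C(1+R)$,
\[
d_R(\varphi)\leq CR/|\varphi|.
\]
\end{theorem}

\subsection{Local mixing}

\begin{theorem}[Local mixing to all orders]\label{t:mixing}
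Suppose that $\Gamma$ is non-additive, for instance Zariski dense. Let $\varphi\in\bC$ and $\beta\in(0,1]$. There are $\kappa>0$ and continuous bilinear forms $C_j$, $j\geq0$, on $C^\beta_{\mathrm{comp}}(\M)$, with $C_0(f,g)=\kappa\,\mu_\varphi(f)\mu_\varphi(g)$, such that
\begin{equation}\label{e:expansion}
\Big|t^{k/2}\int f(ze^{tu_\varphi})g(z)\dd\mu_\varphi(z)-\sum_{j=0}^Nt^{-j}C_j(f,g)\Big|\leq C_{N,K}\,t^{-N-1}\|f\|_{C^\beta}\|g\|_{C^\beta}
\end{equation}
for all $N\geq0$, all $t\geq1$, and all $f,g$ supported in a compact set $K\subset\M$.
\end{theorem}

In \cite[Theorem 1.8]{GLW} the number of derivatives of $f$ and $g$ depends on $N$, whereas here one H\"older norm controls all orders. Theorem \ref{t:formula} below is more precise. It gives the correlation function up to an exponentially small error, uniformly under translations by $\ker\varphi$.

When $P$ is minimal, $M$ is compact and $\mu_\varphi$ lifts to an $M$-invariant measure on $\Gamma\backslash G$.

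\begin{theorem}[Local mixing on $\Gamma\backslash G$]\label{t:frame}
Suppose that $P$ is minimal, that $G$ has no compact factor and that $\Gamma$ is Zariski dense. Then \eqref{e:expansion} holds for $f,g\in C^\beta_{\mathrm{comp}}(\Gamma\backslash G)$, with continuous bilinear forms $C_j$ on that space.
\end{theorem}

Here $C_0(f,g)=\kappa\,\mu_\varphi(f)\mu_\varphi(g)$ if $M$ is connected. In general the leading term also involves $M/M^\circ$, as found in \cite{CS23}.

Following \cite[\S2.4]{GLW}, say that $\Gamma$ has \emph{full rank} if $\lambda(\Gamma)$ spans $\fa$, and is \emph{non-arithmetic} if no nonzero $\xi\in\fa^*$ maps $\lambda(\Gamma)$ into $2\pi\Z$. These two properties do not give any power saving.

\begin{proposition}[Non-arithmeticity is not enough]\label{p:counter}
There is a free, Borel Anosov, non-arithmetic subgroup of $\mathrm{SL}_3(\R)$ of full rank, and a compact set $K\subset\M$, with the following property. For no choice of $\varphi\in\bC$, of $\kappa,\delta,C>0$ and of $\ell\in\Z_{\geq0}$ does
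\[
\Big|t^{1/2}\int f(ze^{tu_\varphi})g(z)\dd\mu_\varphi(z)-\kappa\,\mu_\varphi(f)\mu_\varphi(g)\Big|\leq Ct^{-\delta}\|f\|_{C^\ell}\|g\|_{C^\ell}
\]
hold for all $t\geq1$ and all smooth $f,g$ supported in $K$.
\end{proposition}

\subsection{Perspectives}

We do not know whether Theorem \ref{t:frame} holds when $G$ has compact factors. The holonomy in such a factor is locally constant, so our method gains nothing from it. We also prove no quantitative lower bound on $d_R(\varphi)$ as $\varphi\to\infty$, and we do not claim that the rate in Theorem \ref{t:nonuniform} is sharp.

\subsection{Comparison with earlier work}

\subsubsection{Local mixing}
The leading term of \eqref{e:expansion} for Zariski dense groups is due to Thirion \cite{Thi}, Sambarino \cite{Sam15,Sam24} and, on $\Gamma\backslash G$, Chow--Sarkar \cite{CS23}. The rate of convergence is raised as an open problem in \cite[\S1.1]{CS24}, and \cite{GLW} settled the Diophantine case. Kim--Oh--Pan \cite{KOP} recently obtained a full expansion with no Diophantine condition in a different setting. They treat Zariski dense relatively Borel Anosov representations of Fuchsian groups with cusps, under a condition on the cusps, for smooth $M$-invariant functions. When $k=0$, exponential mixing was known for irreducible projective Anosov groups \cite{DMS1}, for Zariski dense groups \cite{CS24}, and for rank-one frame flows \cite{SW,CS22}.

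\subsubsection{Spectral gaps}
For Zariski dense groups, Chow--Sarkar \cite{CS24} proved a gap for the restriction of the zeta function to the complex line $\C\varphi$. This corresponds to frequencies in $\R\varphi$, while Theorem \ref{t:gap} concerns all of $\fa^*$. For random walks on split groups, a gap in all frequency directions was proved by Li \cite{Li} using sum-product estimates.

\subsubsection{Methods}
We follow the scheme of Dolgopyat \cite{Dol}, see also \cite{Nau}, with unitary representations as in \cite{SW}. Metrics built from cylinders were used by Stoyanov \cite{Sto}, and scales depending on the point by Tsujii--Zhang \cite{TZ}. Expanding a cross-ratio in the directions of the simple roots goes back to Benoist \cite{Ben00}; see also \cite{GQX}. The closest precedent is \cite{KOP}, where non-integrability in every direction of $\fa$ is obtained at scales adapted to the simple roots.

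As observed in \cite[\S1.1]{CS24}, the non-concentration property used in rank one fails in higher rank. We avoid it by stopping each cylinder at a depth which depends on the frequency through its size in each simple root. After renormalization by an element of $L$, non-integrability becomes a statement about a compact family of bilinear maps. It then follows from Zariski density, for any hyperbolic group and any parabolic subgroup.

\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{s:coding}, we code the action by a cocycle with values in $L$.
\item In \S\ref{s:transfer}, we prove the Dolgopyat estimate.
\item In \S\ref{s:gap}, we prove Theorems \ref{t:gap} and \ref{t:nonuniform}.
\item In \S\ref{s:mixing}, we prove Theorems \ref{t:mixing} and \ref{t:frame}, and Proposition \ref{p:counter}.
\end{itemize}

\subsection{Notation and conventions}
For $s\in\fa_\C^*$ and $\ell=me^a\in L$, we write $s(\ell):=s(a)$. Representations of $M$ are extended to $L$ trivially on $A$. Lie algebras carry the Euclidean norm defined by the Cartan involution. The positive constants $c,C,\delta$ may change from line to line. Standard facts on subshifts (the Ruelle--Perron--Frobenius theorem, the Liv\v{s}ic theorem, derivatives of the pressure) are taken from \cite[Chapters 2--4]{PP}.

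\section{Symbolic coding and the Levi cocycle}\label{s:coding}

We fix $\varphi\in\bC$ and set $u:=u_\varphi$, $\fh:=\ker\varphi$ and $\scrK:=\scrJ/\exp\fh$. We identify $\fh^*$ with the annihilator $T_\varphi\bC$ of $u$.

\subsection{Markov partitions}\label{ss:markov}

By \cite[Proposition 7.14 and \S4.3]{GLW}, $\scrK$ is a basic set of entropy $1$ for the smooth flow generated by $u$ on $\M/\exp\fh$. It is the quotient by $\Gamma$ of
\[
\widetilde\scrK\simeq\{(p^+,p^-)\in\partial\Gamma\times\partial\Gamma~:~p^+\neq p^-\}\times\R .
\]
The coordinate $p^+$ is constant on weak stable leaves, and $p^-$ on weak unstable leaves.

A Markov family of small rectangles gives a subshift of finite type $(\Sigma,\sigma)$ with the following properties, see \cite{Bow} and \cite[Chapter 9]{PP}.
\begin{enumerate}[label=(C\arabic*)]
\item There is a H\"older, bounded-to-one semiconjugacy from a suspension of $\Sigma$, with H\"older roof function, onto $\scrK$. It maps the measure of maximal entropy to the measure of maximal entropy.
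\item There is a closed invariant set $\scrK_\partial\subsetneq\scrK$ such that the preimage of each primitive closed orbit outside $\scrK_\partial$ is a single primitive closed orbit of the same length.
\end{enumerate}
Replacing $\sigma$ by a power restricted to one cyclic class does not change the suspension, so we assume that $\sigma$ is mixing.

Let $\Sigma_j^+$ be the set of \emph{futures} $x=(x_n)_{n\geq0}$ with $x_0=j$, and $\Sigma_j^-$ the set of \emph{pasts} $y=(y_n)_{n\leq0}$ with $y_0=j$. Thus $\Sigma=\bigsqcup_j\Sigma_j^-\times\Sigma_j^+$, and we set $\Sigma^\pm:=\bigsqcup_j\Sigma^\pm_j$. An admissible word $w=w_0\dots w_n$ has length $|w|=n$ and goes from $w_0$ to $w_n$. The concatenations $ww'$, $wx$ and $yw$ identify the common letter, and $[w]:=w\Sigma^+_{w_n}$.

Lift each rectangle to $\widetilde\scrK$. For each allowed transition $ij$, the flow leads from the lift of the $i$-th rectangle to a translate, by some $\gamma_{ij}\in\Gamma$, of the lift of the $j$-th. Set $\gamma_w:=\gamma_{w_0w_1}\cdots\gamma_{w_{n-1}w_n}$. By the Markov property, the lifted point coded by $(y,x)$ has endpoints of the form $p^+(x)\neq p^-(y)$, and
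\begin{equation}\label{e:equiv}
p^+(wx)=\gamma_wp^+(x),\qquad p^-(yw)=\gamma_w^{-1}p^-(y).
\end{equation}
The maps $p^\pm$ are continuous. The flow box over a rectangle has nonempty interior in $\widetilde\scrK$, so each set $p^\pm(\Sigma_j^\pm)$ has nonempty interior in $\partial\Gamma$.

\subsection{The cocycle}\label{ss:cocycle}

In \S\ref{ss:cocycle} and \S\ref{ss:rates}, $\rho:\Gamma\to G$ is any $P$-Anosov representation. The pair $(G,P)$ need not be the one used to build the coding. The \emph{tautological case} is the one where $\rho$ is the original inclusion. Composing $p^\pm$ with the boundary maps of $\rho$ gives continuous maps $\omega^\pm:\Sigma^\pm\to G/P^\pm$. The flags $\omega^+(x)$ and $\omega^-(y)$ are transverse whenever $x_0=y_0$.

For each letter $j$, fix $(y^j,x^j)\in\Sigma_j^-\times\Sigma_j^+$ and $\sg_j\in G$ with $\sg_jP^+=\omega^+(x^j)$ and $\sg_jP^-=\omega^-(y^j)$. By transversality, for $(y,x)\in\Sigma_j^-\times\Sigma_j^+$ there are unique $U(x)\in N^-$ and $S(y)\in N^+$ with
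\[
\omega^+(x)=\sg_jU(x)P^+,\qquad\omega^-(y)=\sg_jS(y)^{-1}P^- ,
\]
and there is a unique decomposition
\[
S(y)U(x)=n^-(y,x)\,\Delta(y,x)\,n^+(y,x)\in N^-LN^+ .
\]
All these functions are continuous, hence bounded. The frame $\sg(y,x):=\sg_jU(x)n^+(y,x)^{-1}$ satisfies $\sg(y,x)P^+=\omega^+(x)$ and $\sg(y,x)P^-=\omega^-(y)$.

For a word $w$ from $i$ to $j$, set $a_w:=\sg_i^{-1}\rho(\gamma_w)\sg_j$ and $y_w:=y^iw$. By \eqref{e:equiv}, we can define $\tau_w(x)\in L$ by
\[
a_wU(x)\in U(wx)\,\tau_w(x)\,N^+,\qquad x\in\Sigma_j^+ .
\]
We put $\ell_w:=\tau_w(x^j)$.

\begin{lemma}\label{l:identities}
The following identities hold:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $U(wx)=U(wx^j)\,\ell_w\,n^-(y_w,x)\,\ell_w^{-1}$ and $\tau_w(x)=\ell_w\Delta(y_w,x)$;
\item $\tau_{ww'}(x)=\tau_w(w'x)\tau_{w'}(x)$, and $\ell_{ww'}\in\ell_w\Delta(\Sigma)\ell_{w'}$;
\item $\rho(\gamma_w)\sg(yw,x)=\sg(y,wx)\tau_w(x)$.
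\end{enumerate}
\end{lemma}

\begin{proof}
Since $U(x^j)=e$, we have $a_w=U(wx^j)\ell_wn$ for some $n\in N^+$. By \eqref{e:equiv}, $a_w^{-1}P^-=S(y_w)^{-1}P^-$, so $n=S(y_w)$. Multiplying on the right by $U(x)$ gives (i). Item (ii) follows from $a_{ww'}=a_wa_{w'}$ and (i). The two sides of (iii) define the same pair of flags, so they differ on the right by an element of $L$. They agree modulo $N^+$ by the definition of $\tau_w$, so they are equal.
\end{proof}

We write $\tau(x):=\tau_{x_0x_1}(\sigma x)$ and $\tau_n(x):=\tau(x)\tau(\sigma x)\cdots\tau(\sigma^{n-1}x)$, so that $\tau_w(x)=\tau_{|w|}(wx)$. Suppose that $\sigma^nx=x$ and let $w=x_0\dots x_n$. By (iii), $\rho(\gamma_w)$ is conjugate to $\tau_n(x)$ by a frame made of its attracting and repelling flags. Hence, as in \cite[Lemma 7.15]{GLW},
\begin{equation}\label{e:periods}
\tau_n(x)\in M\exp\lambda(\rho(\gamma_w)).
\end{equation}

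In the tautological case, $\sg$ and $\tau$ are H\"older by (C1). Item (iii) then shows that $\varphi(\tau)$ is cohomologous to the roof function. In particular $-\varphi(\tau)$ has pressure zero, and
\begin{equation}\label{e:roof}
\varphi(\tau_n(x))\geq cn-C.
\end{equation}

\subsection{Contraction rates}\label{ss:rates}

Let $\Theta$ be the set of simple restricted roots occurring in $\fn^+$. Their restrictions to $\fa$ form a basis of $\fa^*$. For a nonzero multi-index $\mathbf m=(m_\alpha)_{\alpha\in\Theta}$, let $\fn^\pm_{\mathbf m}\subset\fn^\pm$ be the $\fa$-weight space of weight $\pm\sum m_\alpha\alpha$. We write $\fn_\alpha^\pm$ when the weight is $\pm\alpha$. These spaces are $L$-invariant, and the Lie algebra $\fn^\pm$ is generated by
\[
V^\pm:=\textstyle\bigoplus_{\alpha\in\Theta}\fn_\alpha^\pm .
\]
The map sending $n\in N^\pm$ to the $V^\pm$-component of $\log n$ is a polynomial homomorphism onto $V^\pm$. Let $X(y,x)\in V^-$ and $Y(y,x)\in V^+$ be the images of $n^-(y,x)$ and $n^+(y,x)$. Finally, set
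\[
r_\alpha(w):=\|\Ad(\ell_w)|_{\fn_\alpha^-}\|.
\]

\begin{lemma}\label{l:span}
Suppose that $\rho(\Gamma)$ is Zariski dense. There is $c>0$ such that, for all $(y',x')\in\Sigma_j^-\times\Sigma_j^+$ and all linear maps $T^\pm$ from $V^\pm$ to a normed space,
\begin{align*}
\max_{x\in\Sigma_j^+}\|T^-(X(y',x)-X(y',x'))\|&\geq c\|T^-\|,\\
\max_{y\in\Sigma_j^-}\|T^+(Y(y,x')-Y(y',x'))\|&\geq c\|T^+\|.
\end{align*}
\end{lemma}

\begin{proof}
The action of $\Gamma$ on $\partial\Gamma$ is minimal, so finitely many translates of $\omega^\pm(\Sigma_j^\pm)$ cover the limit set in $G/P^\pm$. The limit set is Zariski dense and the flag variety is irreducible. Hence $\omega^\pm(\Sigma_j^\pm)$ is Zariski dense.

By Hahn--Banach we may assume that $T^\pm$ are real linear forms of norm one. By compactness it then suffices to show that the two maxima are nonzero. We have
\[
\omega^+(x)=\sg_jS(y')^{-1}n^-(y',x)P^+,\qquad\omega^-(y)=\sg_jU(x')n^+(y,x')^{-1}P^- .
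\]
If a maximum vanished, $\omega^+(\Sigma_j^+)$ or $\omega^-(\Sigma_j^-)$ would lie in the zero set of a nonconstant polynomial on an affine chart. This contradicts Zariski density.
\end{proof}

\begin{lemma}\label{l:rates}
Suppose that $\rho(\Gamma)$ is Zariski dense. There are $C>0$ and $\theta\in(0,1)$ such that
\begin{gather}
C^{-|w'|}r_\alpha(w)\leq r_\alpha(ww')\leq Cr_\alpha(w)r_\alpha(w'),\qquad r_\alpha(w)\leq C\theta^{|w|},\label{e:rates}\\
\|\Ad(\ell_w)|_{\fn^-_{\mathbf m}}\|\leq C\textstyle\prod_\alpha r_\alpha(w)^{m_\alpha}.\label{e:higher}
\end{gather}
Moreover, $U$ and $\tau$ are H\"older.
\end{lemma}

\begin{proof}
The first two inequalities follow from Lemma \ref{l:identities}(ii), the lower bound by adding one letter at a time. The space $\fn^-_{\mathbf m}$ is spanned by iterated brackets with $m_\alpha$ entries in each $\fn_\alpha^-$, which gives \eqref{e:higher}. By Lemma \ref{l:identities}(i),
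\begin{equation}\label{e:increment}
U(wx')^{-1}U(wx)=\exp(\Ad(\ell_w)Z_0),\qquad Z_0:=\log\big(n^-(y_w,x')^{-1}n^-(y_w,x)\big).
\end{equation}
The vector $Z_0$ is bounded and its $V^-$-component is $X(y_w,x)-X(y_w,x')$. As $|w|\to\infty$, the left-hand side tends to $e$ uniformly, because $U$ is continuous. Lemma \ref{l:span} with $T^-=\Ad(\ell_w)|_{V^-}$ shows that $r_\alpha(w)\to0$ uniformly. The decay is exponential by submultiplicativity. The last assertion now follows from \eqref{e:higher} and \eqref{e:increment}.
\end{proof}

\subsection{Reduction to a Zariski dense representation}\label{ss:reduction}

We return to the original pair $(G,P)$. Let $\Gamma_0$ be the intersection of $\Gamma$ with the identity component of its Zariski closure. It is a normal subgroup of finite index.

If $\Gamma$ is non-additive, so is $\Gamma_0$. Indeed, suppose that $\xi\circ\lambda$ is a homomorphism on $\Gamma_0$. It is invariant under conjugation by $\Gamma$, so it extends to a homomorphism $\Gamma\to\R$. This extension equals $\xi\circ\lambda$, because $\lambda(\gamma^n)=n\lambda(\gamma)$ for $n>0$.

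The two groups have the same critical hypersurface. Resonant states, test functions and $\mu_\varphi$ lift to the finite cover $\Gamma_0\backslash\Omega$. To prove Theorem \ref{t:mixing} and the implication (i)$\Rightarrow$(ii) of Theorem \ref{t:gap}, we may therefore assume that the Zariski closure of $\Gamma$ is connected.

\begin{lemma}\label{l:reduction}
Suppose that $\Gamma$ is non-additive and has connected Zariski closure. There are a pair $(G',P')$ as in \S\ref{ss:setting}, a $P'$-Anosov representation $\rho:\Gamma\to G'$ with Zariski dense image, an injective linear map $\fa^*\ni\xi\mapsto\xi'\in(\fa')^*$ and a linear map $\fa^*\ni\xi\mapsto h_\xi\in\mathrm{Hom}(\Gamma,\R)$ such that
\[
\xi(\lambda(\gamma))=\xi'(\lambda'(\rho(\gamma)))+h_\xi(\gamma),\qquad\gamma\in\Gamma.
\]
\end{lemma}

If $\Gamma$ is Zariski dense, one simply takes the inclusion for $\rho$.

\begin{proof}
Let $\mathbf H$ be the Zariski closure of $\Gamma$. Let $G'$ be the group of real points of the quotient of $\mathbf H$ by its radical, and $\rho$ the natural map. In this proof $\lambda'$ denotes the full Jordan projection of $G'$.

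For $\alpha\in\Theta$, let $V_\alpha$ be the Tits representation of $G$ attached to $\alpha$, see \cite[\S3]{GGKW}. Its highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$, and the $\chi_\alpha$ form a basis of $\fa^*$. The group $\Gamma$ is projective Anosov on $V_\alpha$. Each $\gamma\neq e$ has a simple top eigenvalue, of modulus $e^{\chi_\alpha(\lambda(\gamma))}$. The other eigenvalues are smaller by a factor at least $e^{c|\gamma|_\infty}$, where $|\gamma|_\infty$ is the stable word length. The top eigenline lies in the image of the boundary map $\partial\Gamma\to\mathbb P(V_\alpha)$.

Take a composition series of the $\Gamma$-module $V_\alpha$. By minimality of $\partial\Gamma$, each of its terms contains either all the limit lines or none. So there is one simple subquotient $W_\alpha$ which carries the top eigenvalue of every $\gamma\neq e$. Since that eigenvalue is real and simple, the commutant of $\Gamma$ in $\mathrm{End}(W_\alpha)$ is $\R$. Thus $W_\alpha$ is absolutely irreducible, and the radical of $\mathbf H$ acts on it by scalars.

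It follows that $W_\alpha$ is an irreducible projective representation of $G'$. Let $\chi'_\alpha$ be its highest restricted weight, and let $h_\alpha(\gamma):=(\dim W_\alpha)^{-1}\log|\det\gamma|_{W_\alpha}|$. The eigenvalues of $\gamma$ on $W_\alpha$ have moduli $\exp(h_\alpha(\gamma)+\chi(\lambda'(\rho(\gamma))))$, where $\chi$ runs over the restricted weights. Hence
\[
\chi_\alpha(\lambda(\gamma))=\chi'_\alpha(\lambda'(\rho(\gamma)))+h_\alpha(\gamma).
\]
Extend $\chi_\alpha\mapsto(\chi'_\alpha,h_\alpha)$ linearly to $\xi\mapsto(\xi',h_\xi)$. If $\xi'=0$ then $\xi$ is additive, so $\xi\mapsto\xi'$ is injective.

Let $\Theta'\neq\emptyset$ be the set of simple restricted roots $\alpha'$ of $G'$ such that $\langle\chi'_\alpha,\alpha'\rangle\neq0$ for some $\alpha$. Let $P'$ be the corresponding parabolic, so that every $\xi'$ lies in $(\fa')^*$. For such $\alpha$ and $\alpha'$, the form $\chi'_\alpha-\alpha'$ is a weight of $W_\alpha$, and therefore $\alpha'(\lambda'(\rho(\gamma)))\geq c|\gamma|_\infty$. By a theorem of Kassel--Potrie \cite{KP}, a linear representation of a hyperbolic group is projective Anosov if the ratio of the two largest moduli of eigenvalues is at least $e^{c|\gamma|_\infty}$. Applied to the Tits representations of $G'$, this shows that $\rho$ is $P'$-Anosov.
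\end{proof}

\section{Transfer operators}\label{s:transfer}

\subsection{Statement}

Give $\Sigma^+$ and $\Sigma$ the distance $\theta^n$, where $n$ is the least absolute value of an index at which two sequences differ. Here $\theta<1$ is any number close enough to $1$, so that Lemma \ref{l:rates} holds and the H\"older functions under consideration are Lipschitz. We write $|f|_\theta$ for the Lipschitz constant and $\|f\|_\theta:=\|f\|_\infty+|f|_\theta$. Norms of transfer operators refer to $\|\cdot\|_\theta$.

Let $\nu$ be the equilibrium state of $-\varphi(\tau)$, for the tautological cocycle. Let $\log p$ be the cohomologous Lipschitz potential on $\Sigma^+$ with $\sum_{\sigma x'=x}p(x')=1$. For a word $v$ ending at $x_0$, put $p_v(x):=\prod_{0\leq j<|v|}p(\sigma^j(vx))$. The operator $\cL$ given by $\cL^nf(x)=\sum_{|v|=n}p_v(x)f(vx)$ satisfies $\cL1=1$, $\cL^*\nu=\nu$ and
\begin{equation}\label{e:rpf}
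\|\cL^nf-\nu(f)\|_\infty\leq Ce^{-\delta n}\|f\|_\theta .
\end{equation}

Let now $\rho:\Gamma\to G$ be a $P$-Anosov representation with Zariski dense image, and let $\tau$ be its cocycle. We consider unitary representations $(\pi,V_\pi)$ of $L$ of two kinds:
\begin{enumerate}[label=(\alph*)]
\item $\pi=e^{i\xi}$ with $\xi\in\fa^*$;
\item $\pi$ is any irreducible unitary representation, where $P$ is minimal and $G$ has no compact factor.
\end{enumerate}
Let $|\pi|$ be the norm of $d\pi:\fl\to\mathrm{End}(V_\pi)$. We also allow a twist $\varsigma:\Sigma^+\to\mathrm U(1)$ which depends only on $x_0,\dots,x_{n_*}$, for a fixed integer $n_*$. For $f:\Sigma^+\to V_\pi$, set $\cL_\pi f:=\cL(\varsigma\,\pi(\tau)^{-1}f)$. Thus
\[
\cL_\pi^nf(x)=\sum_{|v|=n}p_v(x)K_v(x)f(vx),\qquad K_v(x):=\pi(\tau_v(x))^{-1}\prod_{0\leq j<n}\varsigma(\sigma^j(vx)).
\]

\begin{theorem}[Dolgopyat estimate in all directions]\label{t:dolgo}
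For every $R>0$ there are $C,\delta>0$ such that, for all $\pi$ as above with $|\pi|\geq R$, all twists $\varsigma$ and all $n\geq0$,
\[
\|\cL_\pi^n\|\leq C(1+|\pi|)^2e^{-\delta n}.
\]
\end{theorem}

We will use it for the tautological cocycle, in two situations.
\begin{enumerate}[label=(\Alph*)]
\item $\Gamma$ is non-additive and has connected Zariski closure. Then $\varrho$ denotes either the trivial character of $L$ or the character $\sgn(\ell):=\operatorname{sign}\det\Ad(\ell)|_{\fn^+}$.
\item The hypotheses of Theorem \ref{t:frame} hold. Then $\varrho$ denotes any irreducible unitary representation of $M$.
\end{enumerate}
For $s\in\fa_\C^*$, set $\cL_{s,\varrho}f:=\cL(e^{-s(\tau)}\varrho(\tau)^{-1}f)$, and let $|\varrho|$ be the norm of $d\varrho$.

\begin{corollary}\label{c:dolgo}
In cases \emph{(A)} and \emph{(B)}, for every $R>0$ there are $C,\delta,\eps>0$ such that
\[
\|\cL_{s,\varrho}^n\|\leq C(1+|s|+|\varrho|)^4e^{-\delta n}\qquad\text{whenever }|\Re s|\leq\eps\text{ and }|\Im s|+|\varrho|\geq R.
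\]
\end{corollary}

\subsection{Non-integrability}

For $\alpha\in\Theta$, the space $\fl_\alpha:=[\fn_\alpha^+,\fn_\alpha^-]$ is an $\Ad(L)$-invariant ideal of $\fl$. Let $|\pi|_\alpha$ be the norm of the restriction of $d\pi$ to $\fl_\alpha$. We measure the size of the cylinder $[w]$ at frequency $\pi$ by
\[
D(w):=\sum_{\alpha\in\Theta}|\pi|_\alpha\,r_\alpha(w).
\]
By \eqref{e:rates},
\begin{equation}\label{e:D}
C^{-|w'|}D(w)\leq D(ww')\leq C\theta^{|w'|}D(w),\qquad D(vw)\leq C\theta^{|v|}D(w).
\end{equation}
We also introduce the bilinear map
\[
B_w:V^+\times V^-\to\mathrm{End}(V_\pi),\qquad B_w(Y,X):=\sum_{\alpha\in\Theta}d\pi\big([Y_\alpha,\Ad(\ell_w)X_\alpha]\big).
\]
Its values are skew-adjoint, and its norm is at most $CD(w)$. From now on, constants do not depend on $\pi$ or $\varsigma$.

\begin{lemma}\label{l:bracket}
We have $\sum_\alpha|\pi|_\alpha\geq c|\pi|$. For every word $w$ and every unit vector $e\in V_\pi$,
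\[
\max_{|X|,|Y|\leq1}\|B_w(Y,X)e\|\geq cD(w).
\]
\end{lemma}

\begin{proof}
For the second claim it suffices to obtain the lower bound $c|\pi|_\alpha r_\alpha(w)$ for each $\alpha$, using $Y\in\fn_\alpha^+$ and $X\in\fn_\alpha^-$.

In case (a), $d\pi=i\Kil(a,\cdot)$ for some $a\in\fa$, where $\Kil$ is the Killing form. Hence $d\pi([Y,X])=i\alpha(a)\Kil(Y,X)$. The Killing form pairs $\fn_\alpha^+$ and $\fn_\alpha^-$ perfectly, so $|\pi|_\alpha$ is comparable to $|\alpha(a)|$. Both claims follow.

In case (b), $\fn^-\oplus\sum_\alpha\fl_\alpha\oplus\fn^+$ is stable under $\fl$ and $V^\pm$, so it is an ideal of $\fg$. The complementary ideal is semisimple and contained in $\fl=\fm\oplus\fa$. It is thus compact, hence zero. So $\sum_\alpha\fl_\alpha=\fl$, which gives the first claim.

Let $(Z_i)$ be an orthonormal basis of $\fl_\alpha$. The group $L$ acts on $\fl_\alpha$ by isometries, so $\sum_id\pi(Z_i)^2$ commutes with $\pi$ and is a scalar. Therefore $\sum_i\|d\pi(Z_i)e\|^2$ does not depend on the unit vector $e$, and it is at least $|\pi|_\alpha^2$. Each $Z_i$ is a fixed linear combination of brackets, so $\|d\pi([Y,X])e\|\geq c|\pi|_\alpha$ for some unit vectors $Y,X$. We conclude because $\Ad(\ell_w)$ is a similarity of $\fn_\alpha^-$ of ratio $r_\alpha(w)$.
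\end{proof}

\begin{lemma}\label{l:linear}
There is $n_0$ with the following property. Let $|w|\geq n_0$, let $x=w\tilde x$ and $x'=w\tilde x'$, and let $y\in\Sigma^-_{w_0}$. Then $W:=\pi(\Delta(y,x')^{-1}\Delta(y,x))$ satisfies $\|W-1\|\leq CD(w)$ and
\[
\big\|W-1-B_w\big(Y(y,x'),\,X(y_w,\tilde x)-X(y_w,\tilde x')\big)\big\|\leq CD(w)\big(D(w)+\theta^{|w|}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{e:increment}, $U(x)=U(x')e^Z$ with $Z=\Ad(\ell_w)Z_0$, where $Z_0$ is bounded and has $V^-$-component $X(y_w,\tilde x)-X(y_w,\tilde x')$. We have $|Z|\leq C\theta^{|w|}$. For $n_0$ large we can therefore write
\[
n^+(y,x')e^{tZ}=n_t^-l_tn_t^+\in N^-LN^+,\qquad0\leq t\leq1,
\]
with $n_t^+=n^+(y,x')+O(\theta^{|w|})$. Then $l_0=e$ and $l_1=\Delta(y,x')^{-1}\Delta(y,x)$. Differentiating gives $l_t^{-1}\dot l_t=\pr_\fl\Ad(n_t^+)Z$.

Decompose $Z=\sum Z_{\mathbf m}$ into weight vectors. Since $V^+$ generates $\fn^+$, the vector $\pr_\fl\Ad(n_t^+)Z_{\mathbf m}$ is a sum of brackets $[Y_1,[Y_2,\dots[Y_q,Z_{\mathbf m}]]]$ in which exactly $m_\alpha$ of the $Y_i$ lie in $\fn_\alpha^+$. If $Y_1\in\fn_\alpha^+$, the inner bracket lies in $\fn_\alpha^-$. Hence
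\[
\pr_\fl\Ad(n_t^+)Z_{\mathbf m}\in\sum_{\alpha\,:\,m_\alpha>0}\fl_\alpha .
\]
If $\sum m_\alpha\geq2$, the image of this vector under $d\pi$ is $O(\theta^{|w|}D(w))$, by \eqref{e:rates} and \eqref{e:higher}. For the remaining terms, $\pr_\fl\Ad(n_t^+)Z_\alpha=[(\log n_t^+)_\alpha,Z_\alpha]$. Altogether,
\[
d\pi(l_t^{-1}\dot l_t)=B_w\big(Y(y,x'),\,X(y_w,\tilde x)-X(y_w,\tilde x')\big)+O(\theta^{|w|}D(w))=O(D(w)).
\]
Now $\partial_t\pi(l_t)=\pi(l_t)\,d\pi(l_t^{-1}\dot l_t)$ and $\pi(l_t)$ is unitary. Integrating once gives $\|\pi(l_t)-1\|\leq CD(w)$. Inserting this bound and integrating again gives the second estimate.
\end{proof}

We take $n_0\geq n_*$. Let $v$ be a word ending at $w_0$, and let $x,x'\in[w]$ with $|w|\geq n_0$. The twist cancels in $K_v(x)K_v(x')^{-1}$, and Lemma \ref{l:identities}(i) gives
\begin{equation}\label{e:K}
K_v(x)K_v(x')^{-1}=\pi\big(\Delta(y_v,x')^{-1}\Delta(y_v,x)\big)^*,\qquad\|K_v(x)-K_v(x')\|\leq CD(w).
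\end{equation}

Let $\eps_0\in(0,1)$. Let $\cP$ be the set of words $w$ with $D(w)\leq\eps_0$ such that no proper prefix of $w$ has this property. The cylinders $[w]$, $w\in\cP$, form a finite partition of $\Sigma^+$. Since $|\pi|\geq R$, Lemma \ref{l:bracket} and \eqref{e:D} give $D(w)\geq cRC^{-|w|}$. So the minimal length of a word of $\cP$ tends to infinity as $\eps_0\to0$, uniformly in $\pi$. For $\eps_0$ small, \eqref{e:D} then gives $c\eps_0\leq D(w)\leq\eps_0$ on $\cP$.

\begin{proposition}[Non-integrability]\label{p:nli}
One can choose $\eps_0>0$, $\eps_1\in(0,1)$ and $N_0$, depending on $R$ but not on $\pi$, such that all words of $\cP$ have length at least $n_0$ and the following holds. Let $N\geq N_0$, $w\in\cP$ and $x'\in[w]$. Let $v'$ be a word of length $N$ ending at $w_0$, and let $e\in V_\pi$ be a unit vector. Then there are $x\in[w]$ and a word $v$ of length $N$ ending at $w_0$ such that
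\[
\big\|K_v(x)K_v(x')^{-1}e-K_{v'}(x)K_{v'}(x')^{-1}e\big\|\geq\eps_1 .
\]
\end{proposition}

\begin{proof}
Write $x'=w\tilde x'$. Apply Lemma \ref{l:span} to the bilinear map $B_w(\cdot,\cdot)e$, first in the second variable and then in the first. With Lemma \ref{l:bracket}, this yields $x=w\tilde x$ and $y\in\Sigma_{w_0}^-$ such that
\[
\big\|B_w\big(Y(y,x')-Y(y_{v'},x'),\,X(y_w,\tilde x)-X(y_w,\tilde x')\big)e\big\|\geq3c_1D(w),
\]
where $c_1>0$ depends only on $\rho$ and the coding. Let $v:=y_{-N}\dots y_0$. The pasts $y$ and $y_v$ share their last $N+1$ letters, and $Y$ is uniformly continuous. For $N_0$ large, the inequality therefore holds with $y_v$ in place of $y$ and $2c_1$ in place of $3c_1$.

Choose $\eps_0$ so small that the error in Lemma \ref{l:linear} is at most $c_1D(w)/2$ for all $w\in\cP$. By \eqref{e:K}, the quantity to be estimated is then at least $c_1D(w)\geq cc_1\eps_0$.
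\end{proof}

\subsection{Proofs}

Call two distinct points $x,x'$ \emph{close} if they lie in the same cylinder of $\cP$. In that case let $x\wedge x'$ be their longest common prefix, and set
\[
d(x,x'):=D(x\wedge x')+\theta^{|x\wedge x'|}.
\]
Let $x,x'$ be close and let $|v|=N$ be large. By \eqref{e:D}, the points $vx$ and $vx'$ are close. By \eqref{e:D}, \eqref{e:K} and bounded distortion,
\begin{equation}\label{e:regular}
\begin{gathered}
d(x,x')\leq C_1,\qquad d(vx,vx')\leq C_1\theta^Nd(x,x'),\\
|\log p_v(x)-\log p_v(x')|+\|K_v(x)-K_v(x')\|\leq C_1d(x,x'),
\end{gathered}
\end{equation}
where $C_1\geq1$ does not depend on $N$.

Given $E\geq1$, a pair of functions $f:\Sigma^+\to V_\pi$ and $H:\Sigma^+\to(0,\infty)$ is called \emph{dominated} if $\|f\|\leq H$ and, for all close $x,x'$,
\[
|\log H(x)-\log H(x')|\leq E\,d(x,x'),\qquad\|f(x)-f(x')\|\leq E\,d(x,x')H(x).
\]

\begin{lemma}\label{l:step}
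There are $E$, $N$ and $\eta'>0$, independent of $\pi$, with the following property. If $(f,H)$ is dominated, there is $H'$ such that $(\cL_\pi^Nf,H')$ is dominated and $\nu(H'^2)\leq(1-\eta')\nu(H^2)$.
\end{lemma}

\begin{proof}
The constant $E$ is chosen in Step 2 and depends only on $C_1$. We then take $N\geq N_0$ so large that $\delta_N:=C_1^2E\theta^N\leq\eps_1/1000$. By \eqref{e:D} and \eqref{e:K}, there is an integer $m$ such that every $K_v$ oscillates by at most $\eps_1/100$ on $[ww']$ whenever $w\in\cP$ and $|w'|=m$.

\emph{Step 1: cancellation.} We claim that, for $\eta>0$ small in terms of $\eps_1$ and $C_1$, each $w\in\cP$ admits words $v=v(w)$ of length $N$ and $w'=w'(w)$ of length $m$ such that
\begin{equation}\label{e:cancel}
\|\cL_\pi^Nf(x)\|\leq\cL^NH(x)-\eta\,p_v(x)H(vx),\qquad x\in[ww'].
\end{equation}
For all $x,x'\in[w]$ and all $v$, we have
\[
|\log H(vx)-\log H(vx')|\leq\delta_N,\qquad\|f(vx)-f(vx')\|\leq\delta_NH(vx).
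\]
Suppose first that $\|f(vx')\|\leq H(vx')/2$ for some $v$ and some $x'\in[w]$. Then $\|f(vx)\|\leq\frac34H(vx)$ on $[w]$, and \eqref{e:cancel} holds for any $w'$.

Otherwise, consider the unit vectors $e_v(x):=K_v(x)f(vx)/\|f(vx)\|$. They satisfy
\[
\|e_v(x)-K_v(x)K_v(x')^{-1}e_v(x')\|\leq4\delta_N,\qquad x,x'\in[w].
\]
Fix $x'$ and $v'$, and apply Proposition \ref{p:nli} with $e=e_{v'}(x')$. We obtain $x$ and $v\neq v'$ such that
\[
\eps_1\leq\|e_v(x')-e_{v'}(x')\|+\|e_v(x)-e_{v'}(x)\|+8\delta_N .
\]
By the choice of $m$, it follows that $\|e_v-e_{v'}\|\geq\eps_1/4$ on a whole cylinder $[ww']$ containing $x$ or $x'$. For unit vectors $e,e'$ and $a,a'>0$, the identity $\|ae+a'e'\|^2=(a+a')^2-aa'\|e-e'\|^2$ gives
\[
\|ae+a'e'\|\leq a+a'-\tfrac14\min(a,a')\|e-e'\|^2 .
\]
We apply this at each $z\in[ww']$, with $a=p_v(z)\|f(vz)\|$ and $a'=p_{v'}(z)\|f(v'z)\|$. The functions $p_v(z)H(vz)$ and $p_{v'}(z)H(v'z)$ vary by a bounded factor on $[w]$. After exchanging $v$ and $v'$ if necessary, we thus have $\min(a,a')\geq c\,p_v(z)H(vz)$ on $[w]$. This proves \eqref{e:cancel}.

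\emph{Step 2: regularity.} Let $\chi:=1-\eta$ on the union of the cylinders $[v(w)\,w\,w'(w)]$, $w\in\cP$, and $\chi:=1$ elsewhere. Set $H':=\cL^N(\chi H)$. Step 1 gives $\|\cL_\pi^Nf\|\leq H'$.

Let $x,x'\in[w]$ be close. If $\chi(vx)\neq\chi(vx')$, then $|x\wedge x'|<|w|+m$, so $d(x,x')\geq cC^{-m}\eps_0$. For $\eta\leq1/2$ small enough, we get $|\log\chi(vx)-\log\chi(vx')|\leq d(x,x')$ in all cases. We now compare the sums over $v$ term by term, using \eqref{e:regular} and $C_1E\theta^N\leq1$. This gives
\begin{gather*}
|\log H'(x)-\log H'(x')|\leq(C_1+2)\,d(x,x'),\\
\|\cL_\pi^Nf(x)-\cL_\pi^Nf(x')\|\leq C_2\,d(x,x')\,\cL^NH(x)\leq2C_2\,d(x,x')H'(x),
\end{gather*}
where $C_2$ depends only on $C_1$. We take $E:=\max(C_1+2,2C_2)$.

\emph{Step 3: contraction.} By Cauchy--Schwarz, $H'^2\leq\cL^N(\chi^2)\,\cL^N(H^2)$. The first factor is at most $1$, and at most $1-\eta(\min p)^N$ on each $[w\,w'(w)]$. The second varies by a bounded factor on each $[w]$, $w\in\cP$. By the Gibbs property, $\nu([ww'])\geq c\,\nu([w])$ with $c$ depending on $m$. Summing over $\cP$ gives
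\[
\nu(H'^2)\leq(1-\eta')\,\nu(\cL^N(H^2))=(1-\eta')\,\nu(H^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dolgo}]
Let $\|f\|_\theta\leq1$. The pair $(f,1)$ is dominated, and $\cL_\pi$ does not increase the $L^2(\nu)$ norm. Iterating Lemma \ref{l:step} gives $\nu(\|\cL_\pi^nf\|^2)\leq Ce^{-\delta n}$.

Since $D(w)\leq C|\pi|\theta^{|w|}$, the bound \eqref{e:K} yields the Lasota--Yorke inequality
\begin{equation}\label{e:LY}
\|\cL_\pi^ng\|_\theta\leq C(1+|\pi|)\|g\|_\infty+\theta^n|g|_\theta .
\end{equation}
In particular the function $\|\cL_\pi^nf\|^2$ has Lipschitz norm at most $C(1+|\pi|)$. By Cauchy--Schwarz and \eqref{e:rpf},
\[
\|\cL_\pi^{2n}f\|_\infty^2\leq\big\|\cL^n(\|\cL_\pi^nf\|^2)\big\|_\infty\leq C(1+|\pi|)e^{-\delta n}.
\]
To conclude, apply \eqref{e:LY} to $g=\cL_\pi^{2n}f$, with $n$, $n+1$ or $n+2$ iterations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dolgo}]
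First let $s=i\xi$ be imaginary. In case (B), apply Theorem \ref{t:dolgo} to $\pi=\varrho\otimes e^{i\xi}$.

In case (A), let $\tau'$ be the cocycle of the representation given by Lemma \ref{l:reduction}. By \eqref{e:periods} and the Liv\v{s}ic theorem, there is a Lipschitz map $b:\Sigma^+\to\fa$ such that
\[
\xi(\tau(x))=\xi'(\tau'(x))+h_\xi(\gamma_{x_0x_1})+\xi(b(\sigma x)-b(x)),\qquad\xi\in\fa^*.
\]
Hence $\cL_{i\xi,\varrho}=e^{-i\xi(b)}\cL_\pi e^{i\xi(b)}$, where $\cL_\pi$ is built from $\tau'$, from $\pi=e^{i\xi'}$ and from $\varsigma(x)=\varrho(\tau(x))^{-1}e^{-ih_\xi(\gamma_{x_0x_1})}$. The function $\varrho(\tau)$ is continuous with values $\pm1$, so $\varsigma$ depends on a bounded number of coordinates. We have $c|\xi|\leq|\pi|\leq C|\xi|$, and multiplication by $e^{\pm i\xi(b)}$ has norm at most $C(1+|\xi|)$. The estimate follows from Theorem \ref{t:dolgo}.

We now add a real part. Let $R\leq1$, let $|\xi|+|\varrho|\geq R$, and let $a\in\fa^*$ be a unit vector. The function
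\[
z\longmapsto\log\|\cL^n_{i\xi+za,\varrho}\|-4\log(1+|\xi|+|\varrho|)
\]
is subharmonic. On the half-disc $\{\Re z\geq0,\ |z|\leq R/2\}$ it is at most $C+Cn$, by the Lasota--Yorke inequality. On the vertical diameter it is at most $C-\delta n$, by the imaginary case with $R/2$ in place of $R$. Seen from $z\in(0,\eps]$, the circular arc has harmonic measure $O(\eps/R)$. For $\eps$ small, the function is therefore at most $C-\delta n/2$ on $(0,\eps]$.
\end{proof}

\section{Essential spectral gap}\label{s:gap}

From now on $\tau$ is the tautological cocycle.

\subsection{Dynamical determinants}\label{ss:det}

Let $\E$ be $\E_m$ or $\E_m^\fo$. By \cite[Theorem 3.14]{GLW}, the resonances of $\E$ are the zeros of an entire function $\zeta_\E$ on $\fa_\C^*$, which continues
\begin{equation}\label{e:det}
\zeta_\E(s)=\exp\Big(-\sum_\gamma\frac{T_\gamma^\sharp}{T_\gamma}\,a_\E(\gamma)\,e^{-s(\lambda(\gamma))}\Big),\qquad a_\E(\gamma)=\pm\frac{\Tr\Lambda^mP_\gamma}{|\det(1-P_\gamma)|}.
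\end{equation}
The sum is over the closed orbits in $\scrK$, identified with conjugacy classes of $\Gamma$. Here $T_\gamma=\varphi(\lambda(\gamma))$ is the period, $T_\gamma^\sharp$ the primitive period and $P_\gamma$ the linearized Poincar\'e map. The sign is $+$ for $\E_m$, and it is the sign of $\det P_\gamma|_{E_s}$ for $\E_m^\fo$.

The spaces $\fn^+$ and $\fn^-$ are dual $L$-modules, so the stable eigenvalues of $P_\gamma$ are the inverses of the unstable ones. By hyperbolicity, up to an error $O(e^{-cT_\gamma})$, the coefficient $a_\E(\gamma)$ equals
\begin{itemize}
\item $0$ if $m\neq d_s$;
\item $1$ if $\E=\E_{d_s}^\fo$;
\item the sign of $\det P_\gamma|_{E_s}$ if $\E=\E_{d_s}$.
\end{itemize}
This last sign is $\sgn(\tau_n(x))$ when $\gamma$ is coded by $x=\sigma^nx$. As $a_\E$ is bounded, the series in \eqref{e:det} converges absolutely for $\Re s\in\bC^+$, and $\zeta_\E$ has no zero there. Set
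\[
Z_n(s,\varrho):=\sum_{\sigma^nx=x}\varrho(\tau_n(x))\,e^{-(\varphi+s)(\tau_n(x))},\qquad\varrho\in\{1,\sgn\}.
\]

\begin{lemma}\label{l:compare}
There are $\eps>0$ and holomorphic functions $F_\E$ on $\{|\Re s|<\eps\}$ with the following properties. If $m\neq d_s$, then $\zeta_\E(\varphi+s)=e^{F_\E(s)}$. If $m=d_s$ and moreover $\varphi+\Re s\in\bC^+$, then
\[
\zeta_\E(\varphi+s)=\exp\Big(F_\E(s)-\sum_{n\geq1}\frac1nZ_n(s,\varrho)\Big),
\]
with $\varrho=1$ for $\E_{d_s}^\fo$ and $\varrho=\sgn$ for $\E_{d_s}$.
\end{lemma}

\begin{proof}
The flow has entropy $1$ and $|\lambda(\gamma)|\leq CT_\gamma$. So the errors $O(e^{-cT_\gamma})$ contribute a series which converges normally for $|\Re s|<\eps$.

By \eqref{e:periods} and (C2), the series of the main terms differs from $\sum_nZ_n/n$ only through the closed orbits in $\scrK_\partial$ and in its preimage. The flow is expansive, and its unique measure of maximal entropy has full support. Hence $\scrK_\partial$ has entropy less than $1$, and the same holds for its preimage. These orbits therefore also contribute a normally convergent series for $\eps$ small.
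\end{proof}

We will use the following result \cite[Theorems 5.5 and 5.6]{PP}. For a complex potential $\psi$ in a neighborhood of $\log p$ in the Lipschitz norm, the transfer operator of $\psi$ has a simple leading eigenvalue $e^{\Pr(\psi)}$, holomorphic in $\psi$, and
\begin{equation}\label{e:PP}
\exp\Big(-\sum_{n\geq1}\frac1n\sum_{\sigma^nx=x}e^{\psi(x)+\dots+\psi(\sigma^{n-1}x)}\Big)=\big(1-e^{\Pr(\psi)}\big)e^{F(\psi)}
\end{equation}
wherever the series converges absolutely, with $F$ holomorphic on the whole neighborhood. Taking $\psi=\log p-z\varphi(\tau)$ and using Lemma \ref{l:compare}, we see that
\[
\mathcal D:=\zeta_{\E_{d_s}^\fo}
\]
vanishes at $\varphi$. As $\varphi$ is arbitrary, $\mathcal D$ vanishes on $\bC$.

\subsection{Proof of Theorem \ref{t:gap}}

\emph{(i) implies (ii).} By \S\ref{ss:reduction} we may assume that we are in case (A). Let $R>0$, and let $|\Im s|>R$ and $|\Re s|<\eps$. We bound $Z_n$ by Ruelle's telescoping argument \cite{Rue,PS}.

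For each word $w$ with $m\leq n$ letters, choose $x_w\in[w]$. When $m=n$ and $[w]$ contains a fixed point of $\sigma^n$, choose that point. Put
\[
S_m:=\sum_{w\text{ with }m\text{ letters}}(\cL_{s,\varrho}^n\mathbf 1_{[w]})(x_w).
\]
Then $S_n=Z_n(s,\varrho)$ and $|S_1|\leq C\|\cL_{s,\varrho}^n\|$. If $\hat w$ is $w$ without its last letter, then $x_w$ and $x_{\hat w}$ are at distance at most $\theta^{m-1}$. Therefore
\[
|S_m-S_{m-1}|\leq\theta^{m-1}\|\cL_{s,\varrho}^{n-m}\|\sum_{w\text{ with }m\text{ letters}}\|\cL_{s,\varrho}^m\mathbf 1_{[w]}\|_\theta .
\]
At each point, $\cL_{s,\varrho}^m\mathbf 1_{[w]}$ has at most one nonzero term. By bounded distortion, the last sum is at most $C(1+|s|)e^{C\eps m}$. For $\eps$ small, Corollary \ref{c:dolgo} gives
\[
|Z_n(s,\varrho)|\leq C(1+|s|)^5e^{-\delta n}.
\]
Thus $\sum_nZ_n/n$ is holomorphic on $\{|\Re s|<\eps,\ |\Im s|>R\}$. Each connected component of this set meets $\{\varphi+\Re s\in\bC^+\}$. By Lemma \ref{l:compare} and analytic continuation, every $\zeta_\E(\varphi+s)$ is the exponential of a holomorphic function there. Hence $d_{2R}(\varphi)\geq\eps$.

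\emph{(ii) implies (iii).} This is immediate.

\emph{(iii) implies (i).} Suppose that $\xi\neq0$ is additive, and let $h:=\xi\circ\lambda$. By Dirichlet's theorem there are $t_q\to+\infty$ and real numbers $b_q(i,j)\to0$ such that $t_qh(\gamma_{ij})\equiv b_q(i,j)$ modulo $2\pi$. By \eqref{e:periods}, $Z_n(z\varphi+it_q\xi,1)$ is the $n$-th periodic sum of the potential
\[
\psi_{q,z}(x):=\log p(x)-z\varphi(\tau(x))-ib_q(x_0,x_1).
\]
For $q$ large and $z$ in a fixed small disc centered at $0$, formula \eqref{e:PP} applies to $\psi_{q,z}$. By Lemma \ref{l:compare} and analytic continuation, $z\mapsto\mathcal D(\varphi+z\varphi+it_q\xi)$ has the same zeros in this disc as $1-e^{\Pr(\psi_{q,z})}$.

As $q\to\infty$, the latter function converges uniformly to $1-e^{\Pr(\log p-z\varphi(\tau))}$, which has a simple zero at $z=0$. By Hurwitz's theorem there are resonances $\varphi+z_q\varphi+it_q\xi$ with $z_q\to0$. Hence $d_R(\varphi)=0$ for every $R$, and $\varphi\in\bC$ was arbitrary.\qed

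\subsection{Proof of Theorem \ref{t:nonuniform}}

We keep $\varphi$ as a base point and estimate $d_R(\varphi')$ for a distant point $\varphi'\in\bC$. Changing the norm only affects $C$, so we assume that $\varphi$ is a unit vector orthogonal to $\fh^*$.

By \cite[Proposition 4.3]{GLW}, $\bC$ is a graph $\{\mathsf c(\xi)\varphi+\xi~:~\xi\in\fh^*\}$, and $\bC^+$ is the region above it. The function $\mathsf c$ is a pressure:
\[
\mathsf c(\xi)=\sup_m\Big(h(m)+\int\xi(\mathsf w)\dd m\Big).
\]
Here $m$ runs over the invariant probability measures on $\scrK$, $h(m)\in[0,1]$ is the entropy, and $\mathsf w$ is a fixed smooth function with values in $\fh$.

Write $\varphi'=\mathsf c(te)\varphi+te$, where $e\in\fh^*$ is a unit vector and $t>0$. Then $|\varphi'|\leq C(1+t)$, so we may assume that $t\geq12R$ and $t\geq c|\varphi'|$. The function $f(x):=\mathsf c(xe)$ is analytic and convex. For $x\geq0$ it satisfies $bx\leq f(x)\leq bx+1$, where $b:=\max_m\int e(\mathsf w)\dd m$. It follows that $b-1/x\leq f'(x)\leq b$. Hence
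\begin{equation}\label{e:flat}
f(x)-f(t)-f'(t)(x-t)\leq\epsilon:=6R/t\leq1/2\qquad\text{for }|x-t|\leq3R.
\end{equation}
Consider the entire function
\[
F(z,w):=\mathcal D\big((f(t)+f'(t)(z-t)+1+w)\varphi+ze\big),\qquad(z,w)\in\C^2,
\]
and let $r(z)\in[0,\infty]$ be the distance from $0$ to the zero set of $F(z,\cdot)$. Recall that $\mathcal D$ has no zero with real part in $\bC^+$. By \eqref{e:flat}, a zero $w$ of $F(z,\cdot)$ with $|z-t|\leq3R$ satisfies $\Re(1+w)\leq\epsilon$. If $\Re z=t$, it even satisfies $\Re(1+w)\leq0$. So $r\geq1-\epsilon$ on this disc, and $r(t)=1$ because $F(t,-1)=\mathcal D(\varphi')=0$.

The complement of $\{F=0\}$ is a domain of holomorphy. By Hartogs' theorem \cite[\S2.6]{Hor}, $v:=-\log r$ is subharmonic on a neighborhood of the disc. It satisfies $v\leq2\epsilon$ on the disc and $v(t)=0$. Let $I:=t+i[R,2R]$, and let $\omega>0$ be the harmonic measure of $I$ seen from $t$ in the disc slit along $I$. By scaling, $\omega$ is an absolute constant. We get
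\[
0=v(t)\leq\omega\max_Iv+2\epsilon .
\]
So there are $z\in I$ and a zero $w$ of $F(z,\cdot)$ with $|w|\leq e^{2\epsilon/\omega}\leq1+C\epsilon$. Then $-C\epsilon\leq\Re(1+w)\leq0$. The corresponding resonance $s$ satisfies $\Re s=\varphi'+\Re(1+w)\varphi$ and $|\Im s|\geq|\Im z|\geq R$. Therefore $d_R(\varphi')\leq C\epsilon\leq CR/|\varphi'|$.\qed

\section{Local mixing}\label{s:mixing}

\subsection{Statement}

In case (A), test functions live on $\M$, we set $Q:=L/M\simeq A$, and only the trivial $\varrho$ occurs. In case (B), they live on $\Gamma\backslash G$ and $Q:=L$. For $q\in Q$, let
\[
\Cor(q):=\int f(zq)g(z)\dd\mu_\varphi(z).
\]

\begin{theorem}[Correlations up to an exponential error]\label{t:formula}
Assume \emph{(A)} or \emph{(B)}, and let $\beta\in(0,1]$. There are $r,\delta>0$, a function $\Phi(\xi)$ and continuous bilinear forms $\mathcal B_\xi$ on $C^\beta_{\mathrm{comp}}$, both analytic on $\{\xi\in\fh^*:|\xi|\leq r\}$, such that
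\[
\Cor(e^{tu+h})=\int_{|\xi|\leq r}e^{t\Phi(\xi)+i\xi(h)}\mathcal B_\xi(f,g)\dd\xi+O\big(e^{-\delta t}\|f\|_{C^\beta}\|g\|_{C^\beta}\big).
\]
The error is uniform in $t\geq1$, in $h\in\fh$, and in $f,g$ supported in a fixed compact set. We have $\Phi(0)=0$ and $d\Phi(0)=0$, the Hessian $d^2\Phi(0)$ is real and negative definite, and $\Re\Phi(\xi)\leq-c|\xi|^2$. In case \emph{(A)}, or if $M$ is connected, $\mathcal B_0(f,g)$ is a fixed positive multiple of $\mu_\varphi(f)\mu_\varphi(g)$.
\end{theorem}

For $k=0$ the integral reduces to $\mathcal B_0(f,g)$, and the convergence is exponential.

\begin{proof}[Proof of Theorems \ref{t:mixing} and \ref{t:frame}]
By \S\ref{ss:reduction}, we may assume (A) or (B). Take $h=0$ in Theorem \ref{t:formula} and apply Laplace's method. That is, substitute $\xi=\xi'/\sqrt t$ and expand the integrand in powers of $t^{-1/2}$. The coefficient of $t^{-j/2}$ is the Gaussian $e^{d^2\Phi(0)(\xi',\xi')/2}$ times a polynomial with the parity of $j$, so the odd terms integrate to zero. The remainders are dominated by a Gaussian, since $\Re\Phi(\xi)\leq-c|\xi|^2$. They involve finitely many derivatives of $\xi\mapsto\mathcal B_\xi(f,g)$, each of which is $O(\|f\|_{C^\beta}\|g\|_{C^\beta})$.
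\end{proof}

\subsection{Proof of Theorem \ref{t:formula}}

We assume that $\|f\|_{C^\beta}=\|g\|_{C^\beta}=1$, and we take $\theta$ close to $1$ in terms of $\beta$. We write $|q|$ for the norm of the logarithm of the $A$-component of $q\in Q$.

\emph{Step 1: lifting.} For $(z,q)\in\Sigma\times Q$, let $\Pi(z,q):=\Gamma\sg(z)q$. By Lemma \ref{l:identities}(iii), $\Pi$ is invariant under
\[
\hat\sigma(z,q):=(\sigma z,\tau(z)^{-1}q),
\]
and this map preserves $\nu\otimes\mathrm dq$. Recall that $\varphi(\tau)$ is cohomologous to the roof function. The quotient of $\Sigma\times Q$ by $\hat\sigma$ and by the subgroup $\{\varphi(q)=0\}$ is therefore the suspension in (C1), and $\nu\otimes\mathrm dq$ induces a multiple of its measure of maximal entropy. We can thus normalize the Haar measure $\mathrm dq$ so that $\Pi$ maps the measure induced on $(\Sigma\times Q)/\hat\sigma$ to $\mu_\varphi$.

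Let $\chi_0(z,q)$ be a smooth, nonnegative, compactly supported function of $\varphi(q)$, equal to $1$ on a large interval. Set $\chi:=\chi_0/\sum_{n\in\Z}\chi_0\circ\hat\sigma^n$. By \eqref{e:roof}, the denominator is at least $1$ and has a bounded number of nonzero terms. Put $\tilde f:=\chi\cdot f\circ\Pi$ and $\tilde g:=\chi\cdot g\circ\Pi$. Since $\exp\fh$ acts properly on $\M$, these functions vanish for $q$ outside a fixed compact set. They are uniformly Lipschitz in $z$, and
\begin{equation}\label{e:renewal}
\Cor(q')=\sum_{n\in\Z}\iint\tilde f(\hat\sigma^n(z,qq'))\,\tilde g(z,q)\dd\nu(z)\dd q .
\end{equation}

\emph{Step 2: removing the past.} We use Sinai's construction. For $l\geq0$, let $z^{(l)}$ be obtained from $z$ by replacing the coordinates of index at most $-l$ with the reference past $y^{z_{-l}}$. Set $f_0(z,q):=\tilde f(z^{(0)},q)$ and $f_l(z,q):=\tilde f(z^{(l)},q)-\tilde f(z^{(l-1)},q)$. Then $\tilde f=\sum_lf_l$ and $|f_l|\leq C\theta^l$. The function $f_l\circ\hat\sigma^l$ depends only on $q$ and on the future $x$ of $z$, and it vanishes for $|q|>C(l+1)$. Hence
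\[
f^\sharp:=\sum_{l\geq0}f_l\circ\hat\sigma^l\qquad\text{satisfies}\qquad|f^\sharp(x,q)|\leq Ce^{-c|q|},\qquad\sum_{n\in\Z}f^\sharp\circ\hat\sigma^n=\sum_{n\in\Z}\tilde f\circ\hat\sigma^n .
\]
We may therefore replace $\tilde f$ by $f^\sharp$ in \eqref{e:renewal}. By \eqref{e:roof}, the terms $n<0$ then contribute $O(e^{-c\varphi(q')})$. In the terms $n\geq0$, we may replace $\tilde g$ by its conditional expectation given the future,
\[
g^\flat(x,q):=\lim_{n\to\infty}\sum_{|v|=n}p_v(x)\,\tilde g((y_v,x),q).
\]
By bounded distortion, $g^\flat$ is uniformly Lipschitz in $x$. We obtain $\Cor(q')=\cR(q')+O(e^{-c\varphi(q')})$, where
\[
\cR(q'):=\sum_{n\geq0}\iint f^\sharp(\sigma^nx,\tau_n(x)^{-1}qq')\,g^\flat(x,q)\dd\nu(x)\dd q .
\]

\emph{Step 3: Laplace transform.} From now on, $s=z\varphi+i\xi$ with $z\in\C$ and $\xi\in\fh^*$, and $\pi(q):=e^{s(q)}\varrho(q)$. For $|\Re z|$ small, the matrix-valued functions
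\[
\hat f(x):=\int f^\sharp(x,q)\pi(q)^{-1}\dd q,\qquad\check g(x):=\int g^\flat(x,q)\pi(q)\dd q
\]
are holomorphic in $s$, with $\|\hat f\|_\infty+\|\check g\|_\theta\leq C$. For $\Re z>0$ small, \eqref{e:roof} allows us to apply Fubini's theorem, and
\begin{equation}\label{e:laplace}
\begin{split}
\hat\cR(s,\varrho):=\int\cR(q)\pi(q)^{-1}\dd q&=\sum_{n\geq0}\int\hat f(\sigma^nx)\,\pi(\tau_n(x))^{-1}\check g(x)\dd\nu(x)\\
&=\int\hat f\cdot(1-\cL_{s,\varrho})^{-1}\check g\dd\nu .
\end{split}
\end{equation}
Here $\cL_{s,\varrho}$ acts column by column. Wherever Corollary \ref{c:dolgo} applies, the right-hand side is holomorphic and
\begin{equation}\label{e:poly}
\|\hat\cR(s,\varrho)\|\leq C(1+|s|+|\varrho|)^4 .
\end{equation}

\emph{Step 4: poles.} It remains to study $s$ near $0$, for the finitely many $\varrho$ with $d\varrho=0$. These are characters, because $M/M^\circ$ is abelian in case (B) \cite[\S14]{BT}.

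If $1$ is not in the spectrum of $\cL_{0,\varrho}$, then $\hat\cR(\cdot,\varrho)$ is holomorphic near $0$. Otherwise, quasi-compactness gives a function $v\neq0$ with $\cL_{0,\varrho}v=v$. Then $|v|\leq\cL|v|$, so $|v|$ is constant. Equality in the triangle inequality gives $\varrho(\tau)^{-1}v=v\circ\sigma$, that is, $\cL_{s,\varrho}=v\,\cL_{s,1}v^{-1}$.

For $s$ near $0$, the operator $\cL_{s,1}$ has a simple leading eigenvalue $e^{\Pr(s)}$, where $\Pr(s)$ continues the pressure of $-(\varphi+s)(\tau)$. The rest of its spectrum stays away from $1$. In all cases, $(1-e^{\Pr(s)})\hat\cR(s,\varrho)$ is thus holomorphic near $0$.

For real $s$ near $0$, we have $\Pr(s)=0$ exactly when $\varphi+s\in\bC$. So $\nu(\xi(\tau))=0$ for $\xi\in\fh^*=T_\varphi\bC$. With $\bar r:=\nu(\varphi(\tau))>0$, we get
\[
\Pr(z\varphi+i\xi)=-\bar rz-\tfrac12\Var_\nu(\xi(\tau))+O(|z|^2+|z||\xi|+|\xi|^3).
\]
If the asymptotic variance $\Var_\nu(\xi(\tau))$ vanished for some $\xi\neq0$, then $\xi(\tau)$ would be a coboundary. The operator $\cL_{i\xi,1}$ would have the eigenvalue $1$, contradicting Corollary \ref{c:dolgo}. By the implicit function theorem, the zeros of $\Pr$ near $0$ form a graph
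\[
z=\Phi(\xi)=-\frac{\Var_\nu(\xi(\tau))}{2\bar r}+O(|\xi|^3),
\]
and $\Phi$ has the stated properties.

We fix constants in the following order.
\begin{itemize}
\item Choose $r_0$ such that the description above holds for $|z|\leq2r_0$ and $|\xi|\leq r_0$.
\item Choose a small $\eps_2<r_0$ such that \eqref{e:poly} holds for $|\Re z|\leq\eps_2$ and $|\Im z|\geq r_0$.
\item Choose $r\leq r_0$, smaller than every nonzero $|\varrho|$, such that $|\Phi(\xi)|\leq\eps_2/2$ and $\Re\Phi(\xi)\leq-c|\xi|^2$ for $|\xi|\leq r$.
\item Choose $\eps_3\leq\eps_2$ such that \eqref{e:poly} holds for $|\Re z|\leq\eps_3$ and $|\xi|+|\varrho|\geq r$.
\end{itemize}

\emph{Step 5: inversion.} Let $m_\eta$ be a standard mollifier on $Q$ at a small scale $\eta$, and set $\cR_\eta(q):=\int\cR(qq')m_\eta(q')\dd q'$. Since $f$ is H\"older, $|\Cor(qq')-\Cor(q)|\leq C\eta^\beta$ for $q'\in\supp m_\eta$. Hence
\[
\Cor(e^{tu+h})=\cR_\eta(e^{tu+h})+O(\eta^\beta+e^{-ct}).
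\]
The transform of $\cR_\eta$ is $\check m_\eta\hat\cR$, where $\check m_\eta:=\int m_\eta(q)\pi(q)\dd q$. Integration by parts with the Laplacian of $Q$ gives $\|\check m_\eta\|\leq C_N\eta^{-N}(1+|s|+|\varrho|)^{-N}$ for every $N$. Both $\dim\varrho$ and the number of $\varrho'$ with $|\varrho'|\leq|\varrho|$ are bounded by a polynomial in $|\varrho|$. We fix $N$ large. Fourier inversion on $Q$ then gives the absolutely convergent formula
\[
\cR_\eta(e^{tu+h})=\sum_\varrho\frac{\dim\varrho}{(2\pi)^k}\int_{\fh^*}\frac1{2\pi i}\int_{\Re z=\eps_3}e^{zt+i\xi(h)}\Tr\big(\check m_\eta\hat\cR\big)(z\varphi+i\xi,\varrho)\dd z\dd\xi .
\]
If $|\xi|+|\varrho|>r$, we move the line of integration to $\Re z=-\eps_3$ and meet no pole. If $|\xi|\leq r$ and $d\varrho=0$, we move it to $\Re z=-\eps_2$ and meet at most the simple pole $z=\Phi(\xi)$. The new lines contribute $O(\eta^{-N}e^{-\eps_3t})$ in total. At the pole we have $\check m_\eta=1+O(\eta)$. Setting
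\[
\mathcal B_\xi(f,g):=(2\pi)^{-k}\sum_{\varrho\,:\,d\varrho=0}\operatorname{Res}_{z=\Phi(\xi)}\hat\cR(z\varphi+i\xi,\varrho),
\]
we obtain the announced formula with the error $O(\eta^\beta+e^{-ct}+\eta^{-N}e^{-\eps_3t})$. This is exponentially small when $\eta$ is a small fixed multiple of $e^{-\eps_3t/(2N)}$.

Finally, the spectral projector of $\cL$ at the eigenvalue $1$ is integration against $\nu$. By \eqref{e:laplace}, the trivial character contributes $(2\pi)^{-k}\bar r^{-1}\mu_\varphi(f)\mu_\varphi(g)$ to $\mathcal B_0(f,g)$. It is the only term in case (A), and also when $M$ is connected.\qed

\subsection{Proof of Proposition \ref{p:counter}}

We use reducible representations of the type studied by Barbot \cite{Bar}. Liouville numbers play the same role as in the slowly mixing suspension flows of Pollicott \cite{Pol}.

Let $\langle\gamma_1,\gamma_2\rangle<\mathrm{SL}_2(\R)$ be a Schottky group and let $\vartheta$ be a Liouville number. Define a homomorphism $h$ by $h(\gamma_1)=\eps$ and $h(\gamma_2)=\eps\vartheta$. Let $\Gamma$ be the image of
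\[
\rho(\gamma):=\begin{pmatrix}e^{h(\gamma)}\gamma&0\\0&e^{-2h(\gamma)}\end{pmatrix}\in\mathrm{SL}_3(\R).
\]
The singular values of $\rho(\gamma)$ are $e^{h(\gamma)}\|\gamma\|^{\pm1}$ and $e^{-2h(\gamma)}$. So $\Gamma$ is Borel Anosov for $\eps>0$ small, and
\[
\lambda\circ\rho=(l+h,\,-2h,\,-l+h),
\]
where $l(\gamma)=l(\gamma^{-1})$ is the logarithm of the spectral radius of $\gamma$. The Jordan projections of $\rho(\gamma_1^{\pm1})$ span $\fa$, so $\Gamma$ has full rank.

Suppose that $al+bh$ takes values in $2\pi\Z$, with $a,b\in\R$. Adding the values at $\gamma$ and $\gamma^{-1}$ shows that $2al$ does too. The values of $l$ generate a dense subgroup of $\R$ \cite{Ben00}, so $a=0$. Then $b=0$, because $\vartheta$ is irrational. Thus $\Gamma$ is non-arithmetic.

The plane of every limit flag contains $e_3$. So if $\sg M$ lies in the preimage $\widetilde\scrJ$ of $\scrJ$, then $\sg e_2\in\R e_3$. The function $\Xi(\sg M):=-\frac12\log|\sg_{32}|$ is therefore smooth near $\widetilde\scrJ$, and
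\[
\Xi(\rho(\gamma)ze^a)=\Xi(z)+h(\gamma)+\xi_0(a),\qquad\xi_0(a_1,a_2,a_3):=-a_2/2 .
\]
Fix $z_0\in\widetilde\scrJ$ with $\Xi(z_0)=0$. Let $\psi\geq0$ be a smooth function with $\psi(z_0)>0$, supported in a small neighborhood of $z_0$ that injects into $\M$. Let $K$ be the image of its support. Let $\chi\geq0$ be smooth and supported in $(-\frac1{10},\frac1{10})$, with $\chi(0)>0$.

Fix $\varphi\in\bC$ and an integer $N$. There are arbitrarily large integers $q$ such that $q\vartheta$ is within $q^{-N}$ of an integer. Let $t:=c_0q^N$ with $c_0>0$ small. Choose $x\in[0,1)$ congruent to $qt\,\xi_0(u_\varphi)/\eps+\frac12$ modulo $1$, and set
\[
g:=\psi\cdot\chi(q\Xi/\eps),\qquad f:=\psi\cdot\chi(q\Xi/\eps-x).
\]
Their $C^\ell$ norms are $O(q^\ell)$. The measure $\mu_\varphi$ is $A$-invariant with support $\scrJ$, and $\Xi$ is affine and nonconstant on $A$-orbits. Hence $\mu_\varphi(f),\mu_\varphi(g)\geq c/q$ for $q$ large.

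We claim that the correlation at time $t$ vanishes. Otherwise $ze^{tu_\varphi}=\rho(\gamma)z'$ for some $\gamma$, with $z\in\supp g$ and $z'\in\supp f$. Applying $\Xi$, we find that $qh(\gamma)/\eps$ is within $\frac15$ of $\frac12+\Z$. On the other hand, the Anosov property bounds the word length of $\gamma$ by $Ct$. So $qh(\gamma)/\eps$ is within $Ctq^{-N}=Cc_0$ of an integer. For $c_0$ small this is a contradiction.

The inequality in Proposition \ref{p:counter} would therefore give $\kappa q^{-2}\leq Cq^{2\ell-N\delta}$ for arbitrarily large $q$. This is false once $N\delta>2\ell+2$.\qed

\end{document}
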